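\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Var}{\mathsf{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Long-range correlations in three-dimensional ice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Local constraints can create correlations over long distances. The classical
example is ice, where the rule that two protons sit near each oxygen atom is
expected to produce a dipolar far field, seen in scattering experiments as pinch
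points. In three dimensions this prediction has remained unproved, even in the
weak form that the correlations do not decay exponentially. We prove this weak
form, with an explicit power law. On the diamond lattice, which describes cubic
ice and pyrochlore spin ice, and on $\Z^3$, the two-point function of the ice
model is not $O(|x|^{-q})$ for any $q>24/5$. We do not reach the predicted
exponent, which is $3$. The proof uses neither reflection positivity nor a small
parameter.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a connected graph drawn in $\R^3$ with straight edges. We assume
that $\Gamma$ is invariant under a lattice $\Lambda$ of translations, with
finitely many orbits of edges, and that all its degrees are even. An \emph{ice
configuration} is an orientation of the edges such that
\begin{equation}
\text{at each vertex, as many arrows enter as leave.}
\tag{ICE}
\end{equation}
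Pauling's ice model \cite{Pau} is the uniform measure $\mu_L$ on the ice
configurations of the torus $T_L=\Gamma/L\Lambda$. We call \emph{ice state} any
weak limit $\mu$ of these measures along a sequence $L\to\infty$. Fix a periodic
reference orientation, let $\vec e$ be the vector of the edge $e$, and put
$s_e=\pm1$ according to whether the arrow on $e$ agrees with $\vec e$ or not.

Rule (ICE) says that the arrows form a divergence-free field. If this field
behaves at large scales like a white noise conditioned to be divergence-free, then
$\langle s_es_f\rangle_\mu$ has a dipolar tail of order $|e-f|^{-3}$. This
prediction goes back to Stillinger and Cotter \cite{SC} and to Youngblood and Axe
\cite{YA}. It is the basis of the theory of spin ice \cite{IGMS,Hen}, and it has
been observed by neutron scattering \cite{Fen}. We show here that the correlations
are indeed of long range. For the diamond and the simple cubic lattices, our
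results can be summarized as follows.

\begin{itemize}
\item[i)] \emph{In every ice state the arrow correlations decay no faster than a
power of the distance.} In particular, the correlation length is infinite. See
Theorem~\ref{th:corr}.
\item[ii)] \emph{The singularity is present at long wavelengths.} The flux through
a smoothed surface of diameter $r$ fluctuates more than it could in a
divergence-free field with short-range correlations. See Theorem~\ref{th:flux}.
\end{itemize}

The square lattice is exactly solvable \cite{Lie67}, and its height function has
logarithmic variance \cite{DHLRR}. In three dimensions, the rigorous results known
to us concern the entropy (see \cite{BBC} and the references therein) and sampling
\cite{MW}. For dimers on $\Z^d$, $d\ge3$, Taggi \cite{Tag} obtained long-range
order of the monomers, and Quitmann and Taggi \cite{QT} obtained macroscopic
double-dimer loops. These proofs rest on reflection positivity and an infrared
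bound, which are not available for the diamond lattice. We know of no earlier
result excluding exponential decay of the arrow correlations of three-dimensional
ice.

We argue by contradiction, using pairs of defects joined by a string of reversed
arrows. A parity argument shows that long strings are not too costly. If the flux
fluctuations were small, the current carried by a string would then be almost
determined by its endpoints, and it would be additive under concatenation. But
four strings can be arranged along a parallelogram, which encloses a nonzero area.

\section{Statement of the main results}

We identify an edge with its midpoint when measuring distances, and we fix a set
$E_0$ of representatives of the edges modulo $\Lambda$. A \emph{symmetry} is an
isometry of $\R^3$ that preserves $\Gamma$ and whose linear part preserves
$\Lambda$.

The finite multigraph $\Gamma/\Lambda$ has even degrees, so $\Gamma$ has a
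$\Lambda$-periodic ice configuration. Its polarization
$\kappa=\sum_{e\in E_0}s_e\vec e$ belongs to $\Lambda$. Two such configurations
differ by the reversal of cycles of $\Gamma/\Lambda$, so the class of $\kappa$
modulo $2\Lambda$ depends only on $\Gamma$ and $\Lambda$. We say that $\Gamma$ is
\emph{odd} if $\kappa\notin2\Lambda$. We say that it has \emph{no axis} if no line
is invariant under the linear parts of all its symmetries.

\begin{theorem}\label{th:corr}
Let $\Gamma$ be odd and have no axis, and let $\mu$ be an ice state. Then, for
every $p>9/5$,
\begin{equation}\label{eq:main}
\sum_{e\in E_0}\sum_f|e-f|^p\,\bigl|\langle s_es_f\rangle_\mu\bigr|=\infty .
\end{equation}
In particular, $\langle s_es_f\rangle_\mu$ is not $O(|e-f|^{-q})$ for any
$q>24/5$.
\end{theorem}

For a $1$-form $A=\sum A_i(x)\,\dd x_i$, put
$A^r=r^{-1}\sum A_i(x/r)\,\dd x_i$. Fix an integer $k\ge1$ and let
\[
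\Var(r)=\sup\Bigl\{\operatorname{Var}_\mu\Bigl(\sum_es_e\int_eA^r\Bigr):\
\operatorname{supp}A\subset\{|x|\le1\},\ \|A\|_{C^k}\le1\Bigr\}.
\]
Correlations of short range would give $\Var(r)=O(r^{-1})$; see
Lemma~\ref{lem:short}.

\begin{theorem}\label{th:flux}
Under the assumptions of Theorem~\ref{th:corr}, for every $k\ge1$ and every
$a>4/5$,
\[
\limsup_{r\to\infty}r^a\,\Var(r)=\infty .
\]
\end{theorem}

\begin{example}
For $\Z^3$ one can take $\kappa=(1,1,1)$. For the diamond lattice, let
$b_1,\dots,b_4$ be the bonds leaving a vertex. The vectors $b_i-b_4$, $i\le3$,
form a basis of $\Lambda$, and $\kappa=b_1-b_2+b_3-b_4$ has coordinates $(1,-1,1)$
in this basis. Both graphs are odd. Both have the rotations of a regular
tetrahedron among their symmetries, so they have no axis.
\end{example}

\begin{remark}
The dipolar prediction is that \eqref{eq:main} holds for $p=0$ and that $\Var(r)$
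is of order $r$. This remains open. Our theorems do not cover hexagonal ice, whose
lattice has an axis.
\end{remark}

Several of our tools have classical models. The exchange of arrows along a path is
used by Mihail and Winkler \cite{MW}, and for matchings in \cite{KRS,vdB}.
Inequality \eqref{eq:SL} is of Simon--Lieb type \cite{Sim,Lie80}; a version for
dimers is proved in \cite{Geo}. Inequality \eqref{eq:gauss} is an analogue of
Newman's Gaussian inequality \cite{New}. The use of odd tori follows Lieb, Schultz
and Mattis \cite{LSM} and Kozma and Sidoravicius \cite{KS}. These tools control the
correlation between two \emph{defects}. The main work of this paper, in
Sections~\ref{sec:length}--\ref{sec:proof}, is to pass from defects to arrows. All
that we need is proved below.

\section{Exchanging arrows between two configurations}

\subsection{Defects and loops}

We work on a large torus $T_L$. Constants $c,C>0$ never depend on $L$.

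Cut each edge at its midpoint. A \emph{configuration} is a choice of an arrow on
each half-edge, subject to (ICE). An edge is a \emph{source} if its two arrows
point away from its midpoint, a \emph{sink} if they both point towards it, and
\emph{regular} otherwise. Sources and sinks are \emph{defects}. Let $\Omega(S,S')$
be the set of configurations with set of sources $S$ and set of sinks $S'$, and let
$Z(S,S')$ be its cardinality. We write $\Omega$ and $Z$ when there are no defects,
and we agree that $\Omega(e,e)=\Omega$. Put
\[
G(e,f)=Z(e,f)/Z .
\]
Reversing all the arrows shows that $G$ is symmetric.

We regard paths and configurations as currents acting on $1$-forms:
$\gamma[A]=\int_\gamma A$ and $\sigma[A]=\frac12\sum_h\int_hA$, where each
half-edge $h$ is oriented by its arrow. Reversing a directed path $\gamma$ in
$\sigma$ then gives $\sigma-\gamma$.

A pairing $P$ of the half-edges at every vertex splits $T_L$ into loops; let $k(P)$
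be their number. Say that $\sigma$ is compatible with $P$ if each pair has one
incoming and one outgoing arrow. Every configuration is compatible with the same
number of pairings. A given $P$ is compatible with $2^{k(P)}$ elements of $\Omega$.
For $e\ne f$, it is compatible with $2^{k(P)-1}$ elements of $\Omega(e,f)$ if $e$
and $f$ lie on the same loop, and with none otherwise. Hence, if $P$ has law
proportional to $2^{k(P)}$,
\begin{equation}\label{eq:loop}
G(e,f)=\tfrac12\,\P(\text{$e$ and $f$ lie on the same loop of $P$}),\qquad e\neq f.
\end{equation}
Changing $P$ at one vertex changes $k(P)$ by a bounded amount. So $G\le1$
everywhere, and $G(e,f)\ge c$ for adjacent edges.

\subsection{Linked pairs}

Let $\sigma,\tau$ be two configurations. At a vertex $v$ they differ on an even
number $2k_v$ of half-edges, of which $k_v$ are incoming for $\sigma$. Match these
with the $k_v$ outgoing ones, and call the matched pairs \emph{links}. The triple
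formed by $\sigma$, $\tau$ and the links is a \emph{linked pair}, and its
\emph{weight} is $\prod_v1/k_v!$. The linked pairs above a given $(\sigma,\tau)$
have total weight $1$.

Glue two links when they contain the two halves of an edge. The resulting
\emph{components} are closed \emph{loops} and open \emph{trails}. The trails end at
the edges that are defects in exactly one of $\sigma,\tau$. Along a component, the
direction of $\sigma$ changes exactly at the edges that are defects in both. We
write $e\sim f$ if $e$ and $f$ lie on the same component.

To \emph{exchange} a set of links is to swap the arrows of $\sigma$ and $\tau$ on
them. This operation is an involution. It preserves (ICE), the links, the weight
and the current $\sigma+\tau$.

For $e\ne f$, a linked pair in $\Omega(e,f)\times\Omega$ has exactly one trail
$\gamma$, which is directed by $\sigma$ from $e$ to $f$. For $g\in\gamma$,
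endpoints included, let $\gamma_g$ be the part of $\gamma$ from $e$ to $g$. Let
$\P_{ef}$ be the normalized weight on these linked pairs.

\begin{lemma}\label{lem:concat}
For $e\ne f$ and any edge $g$,
\begin{equation}\label{eq:concat}
G(e,f)\,\P_{ef}(g\in\gamma)=G(e,g)\,G(g,f).
\end{equation}
Given $g\in\gamma$, the configurations $\tau+\gamma_g$ and $\sigma-\gamma_g$ are
independent and uniform in $\Omega(e,g)$ and $\Omega(g,f)$.
\end{lemma}

\begin{proof}
Exchanging $\gamma_g$ gives a linked pair in $\Omega(g,f)\times\Omega(e,g)$. We
check that every such pair is obtained. This is clear if $g\in\{e,f\}$. Otherwise
the pair has one trail, with ends $e$ and $f$, and the first configuration points
towards the end at both of them. So the direction changes along the trail, which
must pass through $g$. Exchanging its part between $e$ and $g$ inverts the map.
\end{proof}

The same bijection gives $G(e,f)\ge G(e,g)G(g,f)$. Therefore $G>0$, and
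\begin{equation}\label{eq:harnack}
G(e',f')\le C\,G(e,f)\quad\text{when $|e-e'|$ and $|f-f'|$ are bounded.}
\end{equation}

\begin{lemma}\label{lem:close}
For $e\ne f$ there is an injection, preserving the weight and $\sigma+\tau$, from
the linked pairs in $\Omega(e,f)\times\Omega(f,e)$ to the linked pairs in
$\Omega\times\Omega$ such that $e\sim f$.
\end{lemma}

\begin{proof}
There is no trail, and the direction changes an even number of times along a loop.
So $e$ and $f$ lie on one loop. Exchange the arc from $e$ to $f$ that starts with a
prescribed half of $e$.
\end{proof}

\begin{lemma}\label{lem:marks}
Let $e,f$ be edges, possibly equal. Let $a_1,b_1,\dots,a_n,b_n$ be distinct edges,
called marks, which differ from $e$ and $f$ if $e\ne f$. Assume that each mark $p$
carries a number $t_p\in[t_*,1]$, and that
$G(p,q)\le\sqrt{t_pt_q}$ for distinct marks, except that for $\{p,q\}=\{a_i,b_i\}$
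we only require $G(p,q)\le\lambda\sqrt{t_pt_q}$, with $\lambda\ge1$. Then the
linked pairs in $\Omega(e,f)\times\Omega$ such that $a_i\sim b_i$ for all $i$ have
total weight at most
\[
C_n\,Z^2\,t_*^{-1}\lambda^{2n}\prod_pt_p .
\]
\end{lemma}

\begin{proof}
In a linked pair in $\Omega(S,S')\times\Omega$, the trail that starts at a given
source $p$ ends at a sink $q$. Exchanging it gives
$Z(S,S')Z\le\sum_qZ(S\setminus p,S'\setminus q)Z(p,q)$. By induction,
\begin{equation}\label{eq:gauss}
Z(S,S')\le Z\sum_{\pi}\prod_{p\in S}G(p,\pi(p)),
\end{equation}
where $\pi$ runs over the bijections from $S$ to $S'$.

In the linked pairs of the statement, each component contains an even number of
marks, which cut it into arcs. Exchange every second arc, leaving the two end arcs
of the trail untouched. On loops, use a rule depending only on the links and the
marks. This map is injective, and it turns each mark into a source of one
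configuration and a sink of the other. The weight is thus at most
$\sum Z(S\cup e,S'\cup f)Z(S',S)$, summed over the splittings of the marks into $S$
and $S'$; here $e$ and $f$ are omitted if $e=f$.

Apply \eqref{eq:gauss} to both factors. Each mark occurs twice in each of the
resulting products. At most two occurrences are coupled with $e$ or $f$, and for
those we use $G\le1$. At most $2n$ factors couple some $a_i$ with $b_i$. The bound
follows.
\end{proof}

\section{Absence of confinement and choice of scales}\label{sec:scales}

Let $\mu$ be the limit of $\mu_{L_n}$. Passing to a subsequence, we may assume that
the functions $G$ of the tori $T_{L_n}$ converge pointwise to a function
$G_\infty>0$.

\begin{proposition}\label{prop:sum}
If $\Gamma$ is odd, then $\sum_fG_\infty(e,f)=\infty$ for every edge $e$.
\end{proposition}

We defer the proof to Section~\ref{sec:sum}, and use the proposition to select
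scales at which long strings are typical. Fix $e_0\in E_0$. For $u\in\Lambda$ write
$G(u)=G(e_0,e_0+u)=G(-u)$, and likewise for $G_\infty$. By \eqref{eq:harnack} and
Proposition~\ref{prop:sum}, $\sum_uG_\infty(u)=\infty$. Hence
\[
\beta=\limsup_{r=2^j\to\infty}\ \frac1{\log r}\,
\log\sum_{r/2<|u|\le r}G_\infty(u)
\]
belongs to $[0,3]$. \emph{In Sections~\ref{sec:length}--\ref{sec:proof}, $r$ tends
to infinity along a sequence that realizes this upper limit.} We write
$F\preceq F'$ for $F\le r^{o(1)}F'$.

Let $B_R$ be the set of edges within distance $R$ of the origin, and put
$B=B_{20r}$. For each $r$ we work on one torus $T_L$, with $L=L_n\ge r^2$ so large
that $G$ and $G_\infty$ agree within a factor $2$ on $B\times B$. Put
\[
\chi=\max_{e\in B}\sum_{f\in B}G(e,f)\ge1,\qquad m=\sum_{r/2<|u|\le r}G(u).
\]
Then $m=r^{\beta+o(1)}$. Since $\beta\ge0$, \eqref{eq:harnack} gives
$\chi\le r^{\beta+o(1)}$. Thus
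\begin{equation}\label{eq:shell}
\chi\preceq m .
\end{equation}

\section{Lengths of loops and trails}\label{sec:length}

We show that the components are essentially never longer than $\chi$. A set of
linked pairs is called \emph{negligible} if its weight is at most $C_Nr^{-N}Z^2$
for every $N$. The constants may depend on $\epsilon$ below, but not on the edges
or sets involved.

\begin{lemma}\label{lem:length}
Let $\epsilon>0$.
\begin{itemize}
\item[(i)] Let $e,f\in B$, possibly equal. Outside a negligible set of linked pairs
in $\Omega(e,f)\times\Omega$, each component contains at most $r^\epsilon\chi$
edges of $B$.
\item[(ii)] Let $Q$ be a set of pairs of distinct edges of $B$ on which $G\le t$.
Outside a negligible set of linked pairs in $\Omega\times\Omega$, the number of
$(p,q)\in Q$ with $p\sim q$ is at most $r^\epsilon(\chi^2+|Q|t^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta=\epsilon/10$ and $t_j=r^{j\delta}\chi/|B|\ge cr^{-3}$. The only
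\emph{block of level} $0$ is $B$. The blocks of level $j\ge1$ are the sets
$\{q\in B:G(p,q)>t_j\}$, with $p\in B$. A block of level $j$ has at most $\chi/t_j$
elements, and it is empty if $j\geq1$ and $t_j\ge1$. So there are boundedly many
levels and $O(r^3)$ nonempty blocks.

Fix $n$, and let $K$ be a nonempty subset of $B$ or of $B\times B$. We thin $K$ as
follows. Each coordinate starts at level $0$. Suppose that a coordinate is at level
$j$, and that one block of level $j+1$ contains this coordinate for more than a
fraction $(10n)^{-2}$ of the elements. Then we discard the other elements and raise
the level of this coordinate. The process stops after boundedly many steps.

It leaves a set $K'$ with $|K'|\ge c_n|K|$, whose $i$-th coordinate lies in a block
$Y_i$ of level $j_i$. With $t^{(i)}=t_{j_i+1}$ we have
\begin{equation}\label{eq:block}
|Y_i|\,t^{(i)}\le r^\delta\chi .
\end{equation}
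Moreover, for each $p\in B$, the $i$-th coordinate $q$ satisfies $G(p,q)>t^{(i)}$
for at most a fraction $(10n)^{-2}$ of the elements of $K'$.

(i) Suppose that a component has more than $r^\epsilon\chi$ edges in $B$, and let
$K$ be the set of these edges other than $e,f$. By \eqref{eq:block}, $t^{(1)}<1$
for large $r$. At least half of the $2n$-tuples in $K'$ satisfy
$G(p,q)\le t^{(1)}$ for any two of their entries. These entries are distinct,
because $G(p,p)=1$. So $Y_1$ contains at least $c_n(r^\epsilon\chi)^{2n}$ such
tuples lying on one component.

For a fixed block, Lemma~\ref{lem:marks} and \eqref{eq:block} bound the weighted
sum of the number of such tuples by $C_nZ^2r^3(r^\delta\chi)^{2n}$. By Markov's
inequality and a union bound over the blocks, the exceptional set has weight at most
$C_nZ^2r^{6-2n(\epsilon-\delta)}$. Since $n$ is arbitrary, it is negligible.

(ii) Let $K=\{(p,q)\in Q:p\sim q\}$. By (i) we may assume that every loop has at
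most $r^\delta\chi$ edges in $B$. If $t^{(i)}\ge1$ for some $i$, then
$|K'|\le|Y_i|\,r^\delta\chi\le r^{2\delta}\chi^2$, and we are done.

Otherwise, attach the number $t^{(i)}$ to each $i$-th coordinate. At least half of
the $n$-tuples of elements of $K'$ satisfy $G(p,q)\le\min(t_p,t_q)$ whenever $p$
and $q$ come from different entries of the tuple. Lemma~\ref{lem:marks} applies to
them, with $\lambda=\max\bigl(1,t/\sqrt{t^{(1)}t^{(2)}}\bigr)$. For fixed blocks,
the weighted sum of the number of these tuples is at most
\[
C_nZ^2r^3\Bigl(\min(|Y_1||Y_2|,|Q|)\,\max(t^{(1)}t^{(2)},t^2)\Bigr)^n
\le C_nZ^2r^3\bigl(r^{2\delta}\chi^2+|Q|t^2\bigr)^n .
\]
We conclude as in (i).
\end{proof}

In particular, for distinct $e,f\in B$ and any random variable
$0\le\Psi\le r^{10}$,
\begin{equation}\label{eq:bias}
G(e,f)\,\E_{ef}\bigl[\Psi\,|\gamma\cap B|\bigr]\preceq
\chi\,G(e,f)\,\E_{ef}\Psi+r^{-20}.
\end{equation}

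\section{Strings in a state with small flux fluctuations}\label{sec:rigid}

We first relate the two theorems. The point is that a localized divergence-free
field has zero mean.

\begin{lemma}\label{lem:short}
If the sum in \eqref{eq:main} is finite for some $p\in(1,2]$, then
$\Var(r)\le Cr^{1-p}$.
\end{lemma}

\begin{proof}
For $x\in\Lambda$ put $I(x)=\sum_{e\in E_0}s_{e+x}\vec e$, and identify $A$ with a
vector field. Then $\int_{e+x}A^r=b(x)\cdot\vec e+O(r^{-2})$, with
$b(x)=r^{-1}A(x/r)$. The error concerns $O(r^3)$ edges and the correlations are
summable, so it contributes $O(r^{-1})$ to the variance. It remains to estimate the
variance of $\sum_xb(x)\cdot I(x)$.

By (ICE), $\sum_f\langle s_es_f\rangle_\mu\int_f\dd\phi=0$ for every compactly
supported smooth $\phi$. Take $\phi=x_i\zeta(x/R)$, with $\zeta$ a cut-off
function, and let $R\to\infty$. By dominated convergence,
$\sum_f\langle s_es_f\rangle_\mu\vec f=0$.

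The spectral density of $I$ is a nonnegative matrix, and its trace is therefore
\[
\sum_x\langle I(0)\cdot I(x)\rangle_\mu\,(\cos\xi\cdot x-1)=O(|\xi|^p).
\]
By Plancherel's and H\"older's inequalities, the variance is at most
$C\|b\|_2^{2-p}\|\nabla b\|_2^p$, where $\nabla$ is the discrete gradient. Finally,
$\|b\|_2^2\le Cr$ and $\|\nabla b\|_2^2\le C/r$.
\end{proof}

From now until the end of Section~\ref{sec:proof}, we assume that
\begin{equation}
\Var(R)\le CR^{-a}\quad\text{for all large $R$, where }4/5<a\le1,
\tag{H}
\end{equation}
and we put $\eta=(a-4/5)/6$.

\subsection{A seminorm on currents}

For a current $J$ and a point $b$ of the torus $\R^3/L\Lambda$, let $|J|_b$ be the
supremum of $|J[A^r(\cdot-b)]|$ over the forms $A$ supported in $\{|x|\le1/4\}$
with $\|A\|_{C^{k+4}}\le1$. We use rotation invariant norms on $C^j$. Put
\[
\|J\|^2=r^{-3}\int e^{-|b|/r}\,|J|_b^2\,\dd b .
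\]
A symmetry that moves the origin by $O(r)$ changes $\|J\|$ by a bounded factor.
Every configuration has seminorm $O(r^2)$, and a path of bounded length has
seminorm $O(1/r)$. By a partition of unity, if $A$ is supported in a fixed ball,
\begin{equation}\label{eq:test}
|J[A^r]|\le C\|A\|_{C^{k+4}}\|J\| .
\end{equation}

Taking $L$ larger if necessary, we also have
\begin{equation}\label{eq:noise}
\E_{\mu_L}\|\sigma\|^2\le Cr^{-a}.
\end{equation}
Indeed, by translation invariance it suffices to estimate
$\sup_{|b|\le C}|\sigma|_b$. Let $\zeta$ be a cut-off function supported in the
unit ball and equal to $1$ for $|x|\le1/2$. Expanding the test forms in Fourier
series bounds this supremum by
\[
C\sum_{n\in\Z^3}\sum_j(1+|n|)^{-k-4}\,
\bigl|\sigma[(\zeta e^{in\cdot x}\dd x_j)^r]\bigr| .
\]
By (H), the $L^2(\mu)$ norm of this expression is at most
$Cr^{-a/2}\sum_n(1+|n|)^{-4}$. It depends on finitely many arrows, so a bound of
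the same order holds under $\mu_L$ for large $L=L_n$.

\subsection{The current of a string is almost deterministic}

Let $J_{ef}$ be the mean of the current $\sigma$ over $\Omega(e,f)$, and let
$V_{ef}$ be the mean of $\|\sigma-J_{ef}\|^2$. Thus $J_{fe}=-J_{ef}$ and
$J_{ee}=0$. We write $J_u$ and $V_u$ when $e=e_0$ and $f=e_0+u$. Put
\[
\Delta(e,g,f)=\|J_{eg}+J_{gf}-J_{ef}\|.
\]

\begin{lemma}\label{lem:cond}
Let $e\ne f$ and $N=\|\sigma-J_{ef}\|+\|\tau\|$. For every edge $g$,
\begin{equation}\label{eq:cond}
\Delta(e,g,f)^2+V_{gf}+\E_{ef}\bigl[\|\gamma_g-J_{eg}\|^2\bigm|g\in\gamma\bigr]
\le C\,\E_{ef}\bigl[N^2\bigm|g\in\gamma\bigr].
\end{equation}
Moreover, for any edges such that $|e-e'|$ and $|f-f'|$ are bounded,
\begin{equation}\label{eq:move}
V_{e'f'}+\|J_{e'f'}-J_{ef}\|^2\le C(V_{ef}+r^{-a}).
\end{equation}
\end{lemma}

\begin{proof}
Condition on $g\in\gamma$. By Lemma~\ref{lem:concat}, $X=\tau+\gamma_g$ and
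$Y=\sigma-\gamma_g$ are independent, with means $J_{eg}$ and $J_{gf}$. They satisfy
$\|X+Y-J_{ef}\|\le N$. Apply Jensen's inequality in $X$, in $Y$, and in both. This
bounds $\Delta(e,g,f)^2$, $V_{eg}$ and $V_{gf}$ by the right-hand side of
\eqref{eq:cond}. The remaining term is handled by
$\|\gamma_g-J_{eg}\|\le\|X-J_{eg}\|+N$.

To prove \eqref{eq:move}, it suffices by symmetry and iteration to replace $e$ by
an adjacent edge $e'$. Reversing two half-edges injects $\Omega(e,e')$ into
$\Omega$, and $G(e,e')\ge c$. So \eqref{eq:noise} gives
$V_{ee'}+\|J_{ee'}\|^2\le Cr^{-a}$, which settles the case $e=f$. If $e\ne f$, then
$\P_{ef}(e'\in\gamma)\ge c$ by \eqref{eq:concat} and \eqref{eq:harnack}, and we
apply \eqref{eq:cond} with $g=e'$.
\end{proof}

A vector $u\in\Lambda$ with $|u|\le4r$ is called \emph{good} if $u=0$, or if
\[
G(u)\ge r^{-3-\eta}\chi\quad\text{and}\quad V_u\le r^{-a+2\eta}.
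\]
The other vectors with $|u|\le4r$ are \emph{bad}. We call $\sum_{u\in U}G(u)$ the
\emph{mass} of a set $U$.

\begin{lemma}\label{lem:good}
The bad vectors have mass $\preceq r^{-\eta}\chi$.
\end{lemma}

\begin{proof}
The vectors with $G(u)<r^{-3-\eta}\chi$ have mass $O(r^{-\eta}\chi)$. Let
$t\ge r^{-3-\eta}\chi$ be a power of $2$, and let $U_t$ be the set of $u$ such that
$0<|u|\le4r$ and $t/2<G(u)\le t$. Note that $|U_t|\,t\le2\chi$.

If $\sigma\in\Omega(p,q)$ and $\tau\in\Omega(q,p)$ are independent and uniform,
Jensen's inequality gives $V_{pq}\le\E\|\sigma+\tau\|^2$. By
Lemma~\ref{lem:close},
\[
G(p,q)^2V_{pq}\le\E\bigl[\|\sigma+\tau\|^2;\ p\sim q\bigr],
\]
where the last expectation is over the linked pairs in $\Omega\times\Omega$. Sum
this over $(p,q)=(e_0+b,e_0+b+u)$, with $b\in\Lambda$, $|b|\le r$ and $u\in U_t$.
By Lemma~\ref{lem:length}(ii) and \eqref{eq:noise},
\[
r^3\sum_{u\in U_t}G(u)^2V_u\preceq r^{-a}\bigl(\chi^2+r^3|U_t|t^2\bigr).
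\]
It follows that $\sum_{u\in U_t}G(u)V_u\preceq r^{-a+\eta}\chi$. There are
$O(\log r)$ relevant values of $t$, and Markov's inequality concludes the proof.
\end{proof}

Let $u\ne0$ be good, let $e\in E_0$ and put $f=e+u$. Multiply \eqref{eq:cond} by
$\P_{ef}(g\in\gamma)$ and sum over $g\in B$. The right-hand side becomes
$C\,\E_{ef}[N^2|\gamma\cap B|]$. By \eqref{eq:bias}, \eqref{eq:noise} and
\eqref{eq:move}, we obtain
\begin{equation}\label{eq:along}
\sum_{g\in B}\P_{ef}(g\in\gamma)\,\Delta(e,g,f)^2
+\E_{ef}\sum_{g\in\gamma\cap B}\|\gamma_g-J_{eg}\|^2\preceq r^{-a+2\eta}\chi .
\end{equation}

\section{Proof of Theorem~\ref{th:corr} and Theorem~\ref{th:flux}}
\label{sec:proof}

Let $\theta_u$ be the translation of currents by $u\in\Lambda$, and put
$D_u=1-\theta_u$. These operators commute. The next lemma compares the mean current
$J_u$, which could be spread over the whole torus, with a path that stays near the
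origin.

\begin{lemma}\label{lem:path}
There is a set $U$ of good vectors with $r/2\le|u|\le2r$, of mass $\succeq\chi$,
with the following property. For each $u\in U$ there are a vector $w\in\Lambda$
with $cr^{3/5}\le|w|\le7r$ and a path $\alpha$ in $B_{7r}$ with displacement
$w+O(1)$, such that
\begin{equation}\label{eq:path}
\|D_u\alpha-D_wJ_u\|\le Cr^{-\eta}\,|w|/r .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of $U$.} Let $\ell=|\gamma\cap B_{2r}|$, and let $\bar\ell(u)$
be its mean under $\P_{e_0,e_0+u}$. Apply \eqref{eq:concat} with $g=e_0+v$ and
$u=v+v'$, where $r/2<|v|,|v'|\le r$ and $v\cdot v'\ge0$. Since $G$ is even,
\[
\sum_{r/2\le|u|\le2r}G(u)\,\bar\ell(u)\ge m^2/2 .
\]
Let $U$ be the set of good vectors in this sum with $\bar\ell(u)\ge m^2/(8\chi)$.
The vectors with smaller $\bar\ell(u)$ contribute at most $m^2/8$. The bad ones
contribute $\preceq r^{-\eta}\chi^2$, by \eqref{eq:bias} and
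Lemma~\ref{lem:good}. In view of \eqref{eq:shell}, $U$ contributes at least
$m^2/4$. On $U$ we have $\chi\preceq\bar\ell(u)\preceq\chi$, so $U$ has mass
$\succeq\chi$.

\medskip
\emph{Step 2: a relation along the trail.} Fix $u\in U$, and put $e=e_0$ and
$f=e_0+u$. Write each $g\in B_{3r}$ as $g=g_0+v$, with $g_0\in E_0$ and
$v=v(g)\in\Lambda$. Since $J_{f,g+u}=\theta_uJ_{eg}$,
\begin{align*}
D_uJ_{eg}-D_vJ_u={}&(J_{eg}+J_{gf}-J_{ef})-(J_{gf}+J_{f,g+u}-J_{g,g+u})\\
&+\theta_v(J_u-J_{g_0,g_0+u}).
\end{align*}
We estimate the squared seminorms of these three terms, summed over $g\in B_{3r}$
with the weights $\P_{ef}(g\in\gamma)$.

The first sum is bounded by \eqref{eq:along}. The second term has seminorm at most
$C\Delta(g_0,f-v,g_0+u)$, and by \eqref{eq:concat} and \eqref{eq:harnack},
\[
\P_{ef}(g\in\gamma)\le C\,\P_{g_0,g_0+u}(f-v\in\gamma).
\]
So the second sum is bounded by \eqref{eq:along} applied to the edges $g_0\in E_0$.
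For the third sum we use \eqref{eq:move} and \eqref{eq:bias}. All three sums are
$\preceq r^{-a+2\eta}\chi$.

For $g\in\gamma\cap B_{3r}$ put $\varepsilon_g=\|D_u\gamma_g-D_{v(g)}J_u\|$. Using
also the second term of \eqref{eq:along}, we get
$\E_{ef}\sum_g\varepsilon_g^2\preceq r^{-a+2\eta}\chi$. Recall that
$\bar\ell(u)\succeq\chi$ and $a=4/5+6\eta$. Hence, for large $r$, there is a
realization of $\gamma$ such that
\begin{equation}\label{eq:up}
\sum_{g\in\gamma\cap B_{3r}}\varepsilon_g^2\le r^{-4/5-3\eta}\,\ell .
\end{equation}

\medskip
\emph{Step 3: a local piece of the trail.} An \emph{excursion} is a maximal run of
consecutive edges of $\gamma$ in $B_{3r}$. We claim that, for a small constant
$c_0$, some excursion contains two edges $g,g'$ with
\begin{equation}\label{eq:pair}
|g-g'|\ge c_0r^{3/5}\quad\text{and}\quad
\varepsilon_g+\varepsilon_{g'}\le r^{-1-\eta}|g-g'| .
\end{equation}
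Suppose not. Consider an excursion that meets $B_{2r}$. Let $n$ be its number of
edges, and let $g_*$ minimize $\varepsilon_g$ on it. Then
$\varepsilon_g\ge\frac12r^{-1-\eta}|g-g_*|$ whenever $|g-g_*|\ge c_0r^{3/5}$.

The excursion has diameter at least $r/2$, because it reaches the boundary of
$B_{3r}$ or is the whole trail. So at least $cr$ of its edges are at distance at
least $r/8$ from $g_*$. If $n\ge r^{9/5}$, then moreover half of its edges are at
distance at least $c_0r^{3/5}$ from $g_*$, since they are distinct. We use the
first fact when $n<r^{9/5}$ and the second otherwise. In both cases the sum of
$\varepsilon_g^2$ over the excursion is at least
\[
c\,r^{-2-2\eta}\,n\,r^{6/5}=c\,n\,r^{-4/5-2\eta}.
\]
Summing over the excursions contradicts \eqref{eq:up}. This proves the claim.

Take $g$ before $g'$ as in \eqref{eq:pair}. Put $w=v(g')-v(g)$ and
$\alpha=\theta_{-v(g)}(\gamma_{g'}-\gamma_g)$. Since
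$D_{v(g')}-D_{v(g)}=\theta_{v(g)}D_w$, estimate \eqref{eq:path} follows from
\eqref{eq:pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flux}]
If the theorem fails, then (H) holds for some $a\in(4/5,1]$. We derive a
contradiction.

\medskip
\emph{Step 1: two directions.} Since $\Gamma$ has no axis, compactness gives $c>0$
and a finite set of symmetries with the following property: for each unit vector
$y$, the linear part $\rho_0$ of one of them satisfies $|y\times\rho_0y|\ge c$.
Divide the unit sphere into finitely many small pieces. We find a subset
$U_1\subset U$ of mass $\succeq\chi$ on which all the directions $w/|w|$ lie in one
piece. We then find a symmetry $\rho$, with linear part $\rho_0$, that maps this
piece to directions uniformly transversal to it.

By \eqref{eq:harnack}, $U_2=\rho_0U_1$ has mass $\succeq\chi$. For $u\in U_1$,
\eqref{eq:move} gives
\[
\|\rho J_u-J_{\rho_0u}\|\le Cr^{-a/2+\eta}=Cr^{-2/5-2\eta}\le Cr^{-\eta}|w|/r .
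\]
Apply $\rho$ to \eqref{eq:path}. We see that each $u'\in U_2$ also has a vector
$w'$ and a path $\alpha'$ satisfying \eqref{eq:path}. For all
$(u,u')\in U_1\times U_2$ we have $|w\times w'|\ge c|w||w'|$.

\medskip
\emph{Step 2: additivity.} For $|u|,|u'|\le2r$ put
\[
d(u,u')=\Delta(e_0,e_0+u,e_0+u+u')=\|J_u+\theta_uJ_{u'}-J_{u+u'}\|,
\]
and give the pair $(u,u')$ the mass $G(u)G(u')$. Note that $d(u,-u)=0$.

By \eqref{eq:concat}, \eqref{eq:bias} and Lemma~\ref{lem:good}, the pairs for which
$u+u'$ is bad have mass $\preceq r^{-\eta}\chi^2$. By \eqref{eq:concat} and
\eqref{eq:along}, the pairs for which $u+u'$ is good and $d(u,u')>r^{-\eta}$ have
mass $\preceq r^{-a+4\eta}\chi^2$. The same holds with $d(u',u)$ in place of
$d(u,u')$. But $U_1\times U_2$ has mass $\succeq\chi^2$. So it contains a pair with
$d(u,u')+d(u',u)\le2r^{-\eta}$. For this pair,
\[
R_1=D_u\alpha-D_wJ_u,\qquad R_2=D_{u'}\alpha'-D_{w'}J_{u'},\qquad
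R_3=D_{u'}J_u-D_uJ_{u'}
\]
satisfy
\[
\|R_1\|\le Cr^{-\eta}|w|/r,\qquad\|R_2\|\le Cr^{-\eta}|w'|/r,\qquad
\|R_3\|\le2r^{-\eta}.
\]

\medskip
\emph{Step 3: the parallelogram.} Eliminating $J_u$ and $J_{u'}$ gives
\begin{equation}\label{eq:para}
D_uD_{u'}\bigl(D_{w'}\alpha-D_w\alpha'\bigr)
=D_{u'}D_{w'}R_1-D_uD_wR_2+D_wD_{w'}R_3 .
\end{equation}
Choose a unit vector $\nu$ such that $|\nu\cdot u|$ and $|\nu\cdot u'|$ are at
least $cr$, and $|(w'\times w)\times\nu|\ge c|w||w'|$. Let $\nu'$ be the unit
vector along $(w'\times w)\times\nu$. Let $A$ be the product of
$(\nu\cdot x)^3\,\nu'\cdot\dd x$ and of a fixed cut-off function equal to $1$ for
$|x|\le20$. We test \eqref{eq:para} against $A^r$ and move the differences onto the
test form.

The operators $D_w$ and $D_{w'}$ then gain the factors $C|w|/r$ and $C|w'|/r$. By
\eqref{eq:test}, the right-hand side is $O(r^{-2-\eta}|w||w'|)$.

On the left-hand side, all the translated paths lie in the region where
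$A^r=r^{-4}(\nu\cdot x)^3\,\nu'\cdot\dd x$. A third difference of this form is
constant, so only the displacements of $\alpha$ and $\alpha'$ matter. The left-hand
side equals
\[
-6r^{-4}(\nu\cdot u)(\nu\cdot u')
\Bigl[(\nu\cdot w')(\nu'\cdot w)-(\nu\cdot w)(\nu'\cdot w')+O(|w|+|w'|)\Bigr].
\]
The first two terms in the bracket add up to $|(w'\times w)\times\nu|$. The
left-hand side therefore has modulus at least $cr^{-2}|w||w'|$. For large $r$ this
is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:corr}]
It suffices to consider $9/5<p\le2$. If the sum in \eqref{eq:main} were finite,
Lemma~\ref{lem:short} would contradict Theorem~\ref{th:flux} with $a=p-1$.
\end{proof}

\section{Proof of Proposition~\ref{prop:sum}}\label{sec:sum}

Suppose that $G_\infty(e,\cdot)$ is summable for one edge $e$, and hence, by
\eqref{eq:harnack}, for all of them. We show that $G$ then decays exponentially on
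the tori $T_{L_n}$. Next we transfer this decay to tori of odd size, where it is
impossible.

\medskip
\emph{Step 1: a local criterion.} Fix a large $R$. Let $W$ be the set of vertices
within distance $R$ of $e$, and let $\partial W$ be the set of edges with exactly
one endpoint in $W$. For $g\in\partial W$, consider the elements of $\Omega(e,g)$
that coincide with some element of $\Omega$ on all the half-edges at vertices
outside $W$. Let $Z\,G^W(e,g)$ be their number.

Let $f$ have no endpoint in $W$. Exchanging the trail from $e$ to $f$ up to its
first edge in $\partial W$ gives
\begin{equation}\label{eq:SL}
G(e,f)\le\sum_{g\in\partial W}G^W(e,g)\,G(g,f).
\end{equation}

Let $\xi$ denote the arrows on the outer halves of $\partial W$. Let $N_\xi$ and
$N_\xi(e,g)$ count their completions inside $W$, respectively with no defect and
with the source $e$ and the sink $g$ only. Then
$G^W(e,g)=\E_{\mu_L}[N_\xi(e,g)/N_\xi]$. Consequently,
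\[
\varphi(\mu_L)=\max_{e\in E_0}\sum_{g\in\partial W}G^W(e,g)
\]
is a continuous function of the law of finitely many arrows. Since $G^W\le G$,
summability allows us to choose $R$ so that $\varphi(\mu)<1$. Iterating
\eqref{eq:SL}, we obtain
\begin{equation}\label{eq:exp}
G(e,f)\le Ce^{-c|e-f|}
\end{equation}
for all large $L$ in any sequence along which $\mu_L\to\mu$.

\medskip
\emph{Step 2: a gas of defects.} For $0<z\le1/2$, let $\mu_{L,z}$ be the measure on
all the configurations of $T_L$ with weight $z$ per defect. Let $zM_L(z)$ be the
mean fraction of defective edges. A given edge is a defect with probability at most
$CzM_L(z)$. We need four facts. In them, $\operatorname{dist}$ denotes the total
variation distance between the laws of the arrows at a fixed finite set $F$ of
vertices.

\smallskip
(a) \emph{If \eqref{eq:exp} holds on $T_L$, then $M_L(z)\le Cz$.}

Pair a configuration in which $e$ is a source with an element of $\Omega$, and
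exchange the trail starting at $e$. This removes two defects from the first
configuration. Hence $\mu_{L,z}(e\text{ is a source})\le z^2\sum_fG(e,f)$.

\smallskip
(b) \emph{If $z'\le z$, then $M_L(z')\le C\min\bigl(z+M_L(z),\,L^3z'\bigr)$.}

Let $n$ be the number of edges and write $z=\tanh h$. Summing over the pairings
$P$, as for \eqref{eq:loop}, shows that the partition function is proportional to
\[
\sum_P\prod_{\omega}\bigl[(1+z)^{|\omega|}+(1-z)^{|\omega|}\bigr]
=(\cosh h)^{-n}\sum_P\prod_\omega2\cosh(h|\omega|),
\]
where $\omega$ runs over the loops of $P$. The logarithm of the last sum is even
and convex in $h$, and its second derivative is at most $n^2$. Its first derivative
is $n\bigl(z+(1-z^2)M_L(z)\bigr)$. Both bounds follow.

\smallskip
(c) \emph{With $z'=z/2$, we have}
\[
\operatorname{dist}(\mu_{L,z},\mu_{L,z'})
\le C\bigl(M_L(z)M_L(z')+zM_L(z)+z'M_L(z')\bigr).
\]

Link two independent samples of these measures. If no trail meets $F$, exchanging
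the loops that meet $F$ swaps the two restrictions to $F$ and preserves the
probability. So it suffices to bound the probability that a given edge $e$ at $F$
lies on a trail. The last two terms account for the case where $e$ is a defect.

If $e$ is regular in both samples, exchange the part of the trail on a prescribed
side of $e$. This map is injective. It makes $e$ a defect of both samples, and it
moves one other defect from one sample to the other. So it multiplies the
probability by at least $zz'/2$. This case thus has probability at most
$CM_L(z)M_L(z')$.

\smallskip
(d) \emph{We have $\operatorname{dist}(\mu_{L,z},\mu_{L+1,z})\le C(1-z^2)^{cL}$.}

Take a ball of radius $cL$ that embeds in both tori. Condition each measure on the
arrows outside this ball, and link two independent samples inside it. Condition
further on the links and on the arrows where the samples agree. What remains is one
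binary choice for each link.

An edge joining two links has weight $1$ if it is regular in both samples, and
$z^2$ otherwise. An edge where a trail ends inside the ball has weight $z$ for both
choices. Write the first weight as $z^2+(1-z^2)\mathbf 1_{\rm regular}$, and call
the edge \emph{cut} when the first term is selected. Given everything else, each
such edge is cut with probability at least $z^2$.

The components are paths or cycles. Therefore, except with probability
$C(1-z^2)^{cL}$, the cuts separate all the links at $F$ from the boundary of the
ball. On that event, exchanging the pieces that meet $F$ preserves the probability
and swaps the restrictions to $F$. This proves (d).

\medskip
\emph{Step 3: passage to odd tori.} Let $L=L_n$, let $L'\in\{L,L+1\}$ be odd, and
put $z=L^{-1/3}$. By (a) and (d), $M_L(z)$ and $M_{L'}(z)$ are both $O(z)$. Apply
(c) at the fugacities $2^{-j}z$, $j\ge0$, and sum with the help of (b). This gives
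\[
\operatorname{dist}(\mu_{L,z},\mu_L)+\operatorname{dist}(\mu_{L',z},\mu_{L'})
\le Cz^2\log L .
\]
Together with (d), this shows that $\mu_{L'}\to\mu$. By Step 1, \eqref{eq:exp}
holds on $T_{L'}$.

\medskip
\emph{Step 4: parity.} For an ice configuration on $T_{L'}$, the polarization
$\sum_es_e\vec e$ is the sum of the displacements of the loops of any compatible
pairing. Each of these displacements belongs to $L'\Lambda$. Two ice configurations
differ by the reversal of directed cycles, so their polarizations are congruent
modulo $2L'\Lambda$. The periodic configuration has polarization $L'^3\kappa$. This
vector is not in $2L'\Lambda$, because $L'$ and $\Gamma$ are odd.

Hence every pairing has a loop with nonzero displacement. Such a loop contains two
edges at distance at least $cL'$. By \eqref{eq:loop},
\[
\sum_{|e-f|\ge cL'}G(e,f)\ge\tfrac12 .
\]
For large $L'$ this contradicts \eqref{eq:exp}. \qed

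\end{document}
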